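\documentclass[fleqn,reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[left=2cm,top=3cm,right=2cm,bottom=3cm]{geometry}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Global Birkhoff Coordinates]{Global Birkhoff Coordinates for a Fifth-Order Bi-Hamiltonian System and Its $N$-Component Analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global Birkhoff coordinates on the whole real periodic $L^2$ phase space of Talati's two-component fifth-order system, and of the modified Drinfeld--Sokolov hierarchy of every simple Lie algebra of rank $N\ge2$. All smooth real periodic solutions are global and almost periodic in time. Talati's system is well posed in $H^1$ and ill posed in every $H^s$ with $s<1$.
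\end{abstract}

\maketitle

\section*{Introduction}

A compatible pair of Hamiltonian operators gives an evolution equation infinitely many commuting integrals through the Magri scheme. This does not show that the integrals are complete, that their level sets are tori, or even that solutions exist. Complete integrability in the sense of Liouville and Arnold asks for canonical coordinates $\zeta_a$ in which the equation reads
\begin{equation}\label{lin}
\dot\zeta_a=\ii\,\Omega_a\zeta_a ,
\end{equation}
with real frequencies $\Omega_a$ that depend only on the moduli $|\zeta_b|$. Such coordinates are called Birkhoff coordinates.

Talati \cite{T} found a two-component fifth-order system that reduces to the Kupershmidt equation, and gave a bi-Hamiltonian structure for it. Mikhailov, Novikov and Wang \cite{MNW} have recently classified the homogeneous integrable two-component hierarchies that start at order three or five, and related the non-triangular S-integrable ones to Drinfeld--Sokolov hierarchies \cite{DS} of rank two. These results are algebraic. Global Birkhoff coordinates on the circle are known for KdV \cite{KP} and defocusing mKdV \cite{KST}, which have rank one and self-adjoint Lax operators. In higher rank self-adjointness is lost. The closest work concerns the third-order operator of the Boussinesq equation \cite{McK,BK}, where the inverse problem is solved for small coefficients. We know of no published global result for Talati's system.

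In this work we construct the coordinates for that system and its analogues of every rank, with no smallness assumption. We then determine the Sobolev threshold for its Cauchy problem.

Several ideas are adapted from earlier work. The actions are modelled on those of Flaschka and McLaughlin \cite{FM}, and the quasimomentum on that of Marchenko and Ostrovskii \cite{MO}. The deformation argument for the spectrum is in the spirit of the Harnack theorem for dimers \cite{KOS}. Averaging over an infinite torus gives local coordinates in \cite{KuP}; we make it global with an Euler-like vector field, as in \cite{Me}. Well-posedness is deduced from the frequencies as in \cite{KM}.

\section*{The System}

Write $u_k=\partial^ku$, where $\partial=\partial_x$. Talati's system is
\begin{equation}\label{sys}
u_t=\partial F^1,\qquad v_t=\partial F^2,
\end{equation}
\begin{align*}
F^1={}&u_4+5u_1u_2-45v_1v_2-30vv_3-5uu_1^2-5u^2u_2+30vu_1v_1+15v^2u_2+15uv_1^2\\
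&+60uvv_2+180vv_1^2+90v^2v_2+30u^2vv_1-180uv^2v_1-90v^3v_1+u^5-30u^3v^2+45uv^4,\\
F^2={}&-9v_4+15u_1v_2+15v_1u_2+10vu_3+90v_1v_2+15vu_1^2+20uvu_2+30v^2u_2+30uu_1v_1\\
&+15u^2v_2+15vv_1^2+15v^2v_2-10u^2vu_1+60uv^2u_1+30v^3u_1-5u^4v+30u^2v^3-9v^5 .
\end{align*}
With the density $\rho_1$ of \cite{T} and $\HH=\frac16\int\rho_1\,dx$, one has $F^1=\delta_u\HH$ and $F^2=\frac13\delta_v\HH$.

Let $\mathfrak g$ be a split real simple Lie algebra of rank $N\ge2$ and Coxeter number $h$. Let $\h$ be its split Cartan subalgebra and $(\,,)$ an invariant form that is positive on $\h$. Denote by $\alpha_j,\alpha_j^\vee,\varpi_j,e_j$ $(1\le j\le N)$ the simple roots, coroots, fundamental weights and simple root vectors. Denote by $\alpha_0,e_0$ the lowest root and its root vector. For a $1$-periodic $\h$-valued function $q$ put
\[
U=q(x)+e_1+\dots+e_N+ze_0,\qquad \Psi'=U\Psi,\quad\Psi(0)=1,\qquad M(z)=\Psi(1).
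\]
The monodromy $M$ lies in the simply connected complex group. Two potentials are \emph{isospectral} if their monodromies have the same characters for every $z$.

The modified Drinfeld--Sokolov hierarchy \cite{DS} consists of flows
\begin{equation}\label{ds}
q_t=\partial\nabla\HH=A'-[U,A].
\end{equation}
Here $A$ is polynomial in $z$, in $q$ and in the derivatives of $q$. The Hamiltonians are the coefficients of the formal diagonalization of $\partial-U$ at $z=\infty$. By a theorem of Feigin and Frenkel \cite{FF}, they span the space of polynomial local functionals (modulo constants) that are integrals of the affine Toda system, that is, for which
\[
\alpha_j(\nabla\HH)=(\partial-\alpha_j(q))\,b_j,\qquad j=0,\dots,N,
\]
with differential polynomials $b_j$.

The next fact is to be expected from \cite{MNW}. We verify it to fix the real form.

\begin{lem}\label{g2}
System \eqref{sys} is the fifth-order flow \eqref{ds} of $\mathfrak g=G_2$.
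\end{lem}

\begin{proof}
Take $q=(u,v)$ and $(q,q)=u^2+3v^2$, so that $\nabla\HH=(F^1,F^2)$. The forms $\alpha_1=2u$, $\alpha_2=v-u$, $\alpha_0=-u-3v$ are the simple roots and the lowest root of $G_2$. The three conditions follow from the identities
\[
F^1=(\partial-2u)B,\qquad F^1+bF^2=(\partial+u+bv)B_b\quad(b=3,-1),
\]
which are checked by expansion, using $b^2=2b+3$. Here
\begin{align*}
B={}&u_3+2uu_2+\tfrac32u_1^2-u^2u_1-\tfrac12u^4-30vv_2-\tfrac{15}2v_1^2+15v^2u_1+15u^2v^2+90v^2v_1-\tfrac{45}2v^4,\\
B_b={}&u_3-9bv_3-uu_2+3u_1^2+b(9uv_2+6u_1v_1+9vu_2)+(18b-3)vv_2+(36b-21)v_1^2\\
&-4u^2u_1+b(12uvu_1+6u^2v_1)+(1-b)(36uvv_1-12v^2u_1)+(36-18b)v^2v_1\\
&+u^4-6bu^3v+12(b-1)u^2v^2+(18b-36)uv^3-9v^4.\qedhere
\end{align*}
\end{proof}

\section*{The new Coordinates}

Let $H^k_c$ be the Sobolev space of real $1$-periodic $\h$-valued functions with mean $c$, and let $L^2_c=H^0_c$. Put $\langle f,g\rangle=\int_0^1(f,g)\,dx$, and write $\|\cdot\|$ for the $L^2$ norm. The operator $\partial$ corresponds to the symplectic form $\omega(f,g)=\langle\partial^{-1}f,g\rangle$ on $L^2_0$. The letter $a$ denotes a pair $(j,n)$ with $1\le j\le N$ and $n\ge1$. Let $\mathfrak s^k$ be the space of complex sequences with $\sum_a n^{2k+1}|\zeta_a|^2<\infty$.

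\begin{prop}\label{p1}
For every $\mathfrak g$ and every $c\in\h$ there is a real analytic diffeomorphism $q\mapsto\zeta$ of $L^2_c$ onto $\mathfrak s^0$ with the following properties.
\begin{enumerate}
\item[(i)] It restricts to a real analytic diffeomorphism of $H^k_c$ onto $\mathfrak s^k$ for every integer $k\ge1$.
\item[(ii)] It is canonical: $q_t=\partial\nabla\HH$ becomes $\dot\zeta_a=\ii\,\partial\HH/\partial\bar\zeta_a$.
\item[(iii)] $\|q-c\|^2=4\pi\sum_an|\zeta_a|^2$.
\item[(iv)] Two potentials are isospectral if and only if they have the same $|\zeta_a|$ for all $a$. Thus every isospectral set is a torus.
\end{enumerate}
\end{prop}

\begin{prop}\label{p2}
Every flow \eqref{ds} takes the form \eqref{lin} in these coordinates. If it has order $m$ and $q(0)\in H^k_c$ with an integer $k\ge m$, there is a unique solution in $C(\mathbb R;H^m)\cap C^1(\mathbb R;L^2)$. This solution is almost periodic in time with values in $H^k$.
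\end{prop}

\begin{prop}\label{p3}
For system \eqref{sys} and every mean $c$ the following hold.
\begin{enumerate}
\item[(i)] For every integer $k\ge1$ and every $T>0$, the solution map extends from smooth data to a continuous map $H^k_c\to C([-T,T];H^k_c)$. All the resulting solutions are almost periodic in $H^k$.
\item[(ii)] For every $t\ne0$ there are smooth data of mean $c$ that converge to a smooth datum in every $H^s$ with $s<1$, while their solutions at time $t$ do not converge to its solution, even as distributions.
\end{enumerate}
\end{prop}

The remaining sections prove these statements.

\section*{The Spectrum}

Give the nodes of the Dynkin diagram signs $\epsilon_j=\pm1$, opposite for neighbours, and put $R_j=\epsilon_j[0,\infty)$. We use these classical facts \cite{St,Ko}.

There is a regular $\Lambda\in\h_{\mathbb C}$ with $(\Lambda,\Lambda)=0$ such that $\re(\lambda\Lambda)$ is strictly dominant for $0<\arg\lambda<\pi/h$. For $\arg\lambda=0$ it lies exactly on the walls with $\epsilon_j=1$, and for $\arg\lambda=\pi/h$ exactly on those with $\epsilon_j=-1$. The Weyl group induces on the plane $\{\xi_1\Lambda+\xi_2\bar\Lambda\}$ the dihedral group with invariants $\xi_1\xi_2$ and $\xi_1^h+\xi_2^h$. Exactly one basic invariant of $\mathfrak g$ has the top degree $h$. For constant $q=c$ the basic invariants of $U$ equal those of $c$, except that the top one is increased by a nonzero multiple of $z$. Finally, the centralizer of $e_0+\dots+e_N$ is orthogonal to $\h$.

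We may therefore rescale $e_0$ by a real number so that the following holds. If $c$ is Weyl conjugate to $\xi_0\Lambda+\bar\xi_0\bar\Lambda$, then $U$ has the same invariants as $\xi_1\Lambda+\xi_2\bar\Lambda$, where
\begin{equation}\label{const}
\xi_1\xi_2=|\xi_0|^2,\qquad \xi_1^h+\xi_2^h=2\re\xi_0^h+z .
\end{equation}
In particular $e_0+\dots+e_N$ is conjugate to $\Lambda$. For general $q$ and $z=\lambda^h$, an $x$-independent conjugation turns $U$ into $\lambda\Lambda+\tilde q$. Here $q\mapsto\tilde q$ is a fixed isometry onto an abelian subspace of $\m$, the sum of the root spaces.

Let $\ell(z)$ be the dominant element of $\h$ for which $\varpi_j(\ell)$ is the logarithm of the spectral radius of $M(z)$ in the fundamental module $L(\varpi_j)$. Put $\ell_j=\alpha_j(\ell)\ge0$. Each $\varpi_j(\ell)$ is continuous and subharmonic. The weights of $L(\varpi_j)$ begin with $\varpi_j$ and $\varpi_j-\alpha_j$, both simple. Every other weight is at most $\varpi_j-\alpha_j-\alpha_l$ for some neighbour $l$ of $j$. Consequently:
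\begin{itemize}
\item Where $\ell_j>0$, one eigenvalue in $L(\varpi_j)$ strictly dominates, and $\varpi_j(\ell)$ is harmonic.
\item Where $\ell_l>0$ for all neighbours $l$ of $j$, two eigenvalues dominate the rest. Their spectral subspace, the \emph{dominant plane}, is holomorphic in $(z,q)$ and real for real arguments.
\end{itemize}

Let $\ZZ$ be the set of $\lambda$ with $\operatorname{dist}(\lambda\beta(\Lambda),\pi\ii\mathbb Z)\ge\delta$ for all roots $\beta$. For $a=(j,n)$, let $\lambda_a$ be the point of the boundary ray over $R_j$ with $|\lambda_a\alpha_j(\Lambda)|=2\pi n$. The complement of $\ZZ$ consists of small discs centred on finitely many arithmetic progressions. So we can fix $\delta$ such that $\ZZ$ contains arbitrarily large annuli about $0$, and a circle $\gamma_a$ of radius less than $\pi/|\alpha_j(\Lambda)|$ about each $\lambda_a$.

For $\lambda\in\ZZ$ the operator $\mathcal D=\partial-\lambda\ad\Lambda$ is invertible on periodic $\m$-valued functions. Its inverse $\RR$ has a uniformly bounded kernel.

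\begin{lem}\label{asy}
Let $\eta$ be small and let $q_*$ be smooth and real. The following hold uniformly for complex $q$ with $\|q-q_*\|<\eta$ and for large $\lambda\in\ZZ$.
\begin{enumerate}
\item[(a)] $M$ is conjugate to $\exp\theta^\sharp$, where $\theta^\sharp\in\h_{\mathbb C}$ is holomorphic in $(\lambda,q)$ and $|\theta^\sharp-\lambda\Lambda|\le C\eta^2$ with $C$ independent of $q_*$ and $\eta$. For $\xi\in\h$, the derivative of $(\xi,\theta^\sharp)$ in the direction $f$ is $\langle Y,\tilde f\rangle$, where $Y$ is periodic and
\[
\mathcal DY=[\tilde q,\xi+Y],\qquad \|Y\|_{L^4}\le C'\big(\|\RR(\tilde q-\tilde q_*)\|_{L^4}+|\lambda|^{-1}\big).
\]
\item[(b)] On bounded sets of complex $H^1$ one may take $q_*=q$. Then $\theta^\sharp=\lambda\Lambda+O(\lambda^{-1})$ and $(\theta^\sharp,\theta^\sharp)=\langle q,q\rangle+O(\lambda^{-1})$.
\item[(c)] If $q$ is real and $0\le\arg\lambda\le\pi/h$, then $\re\theta^\sharp=\ell(z)$. Moreover $\ell_j(z)=0$ exactly when $z\in R_j$, and there $\exp\alpha_j(\theta^\sharp)$ is not real.
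\end{enumerate}
\end{lem}

\begin{proof}
First let $p$ be $\mathfrak g_{\mathbb C}$-valued with $\|p\|\le C\eta$. The gauge transformation $e^\chi$, with $\chi$ periodic and $\m$-valued, takes $\lambda\Lambda+p$ to $\lambda\Lambda+d$, where
\[
d=e^{-\ad\chi}p-\frac{1-e^{-\ad\chi}}{\ad\chi}\,\mathcal D\chi .
\]
For small $\chi$, the condition $d\in\h_{\mathbb C}$ is equivalent to $\chi=\RR(p_\m+T(\chi)p)$, with an analytic matrix function $T$ vanishing at $0$. This equation is a contraction in $L^\infty$. Its solution satisfies
\[
\|\chi\|_{L^\infty}\le C\|p\|,\qquad\|\chi\|_{L^4}\le2\|\RR p_\m\|_{L^4},\qquad\|d-p_\h\|_{L^1}\le C\|p\|^2 .
\]

Define $\chi_*\in\m$ by $[\chi_*,\Lambda]=\tilde q_*$. The gauge transformation $e^{\chi_*/\lambda}$ takes $\lambda\Lambda+\tilde q$ to $\lambda\Lambda+p$ with $p=\tilde q-\tilde q_*+O(\lambda^{-1})$ in $L^2$. Put $g=e^{\chi_*/\lambda}e^\chi$, $\theta^\sharp=\lambda\Lambda+\int d$ and $Y=\mathrm{Ad}_g\xi-\xi$. This proves (a), because a variation of $g$ does not change $\int(\xi,d)$.

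If $q_*=q$, then $p=-\lambda^{-1}(\frac12[\chi_*,\tilde q]+\chi_*')+O(\lambda^{-2})$. Since $(\Lambda,[\chi_*,\tilde q])=-(q,q)$ and $(\Lambda,\Lambda)=0$, we obtain (b).

Everything so far also holds with $\delta/2$ in place of $\delta$. By Cauchy's estimate, $d\theta^\sharp/d\lambda$ is therefore close to $\Lambda$. At distance at least a small fixed multiple of $\delta$ from the boundary rays, (c) follows from (a). On the ray over $R_j$, the two dominant eigenvalues in $L(\varpi_j)$ belong to a real $2\times2$ matrix. Their ratio $\exp\alpha_j(\theta^\sharp)$ is close to the unimodular number $e^{\lambda\alpha_j(\Lambda)}$, so it is not real. Hence they are complex conjugate, and $\re\alpha_j(\theta^\sharp)=0$. The derivative estimate shows that this real part increases as $\lambda$ enters the sector.
\end{proof}

The following property replaces self-adjointness:
\begin{equation}\tag{S}
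\ell_j(z)>0\quad\text{for all } j \text{ and all } z\notin R_j .
\end{equation}
Before proving it, we record its consequences when it holds in a disc $D$ centred at $0$.

The dominant eigenvalue in $L(\varpi_j)$ is holomorphic on $D\setminus R_j$ and real for real $z$. It has a positive limit at $0$, because $M(0)$ has positive eigenvalues. Let $\theta_j$ be its logarithm with real limit at $0$, and put $\theta=\sum\theta_j\alpha_j^\vee$. In the upper half-plane $M$ is conjugate to $e^\theta$, and $\re\theta=\ell$. Also $\theta(0)$ is Weyl conjugate to the mean of $q$.

The dominant plane exists near $R_j\setminus\{0\}$. The determinant of $M$ on it is $\exp\sum_{l\ne j}|\alpha_j(\alpha_l^\vee)|\theta_l$, which is positive on $R_j$. Dividing by its square root gives a matrix $\mathsf m\in SL_2$ with eigenvalues $e^{\pm\kappa_j}$, where $\kappa_j=\alpha_j(\theta)/2$. The function $\Delta_j=\frac12\operatorname{tr}\mathsf m=\cosh\kappa_j$ is holomorphic and real on $R_j$, and $\ell_j=0$ means $\Delta_j\in[-1,1]$. It follows that $\theta$ extends continuously to the real axis from above. It also depends continuously on the function $M$.

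Suppose that $\Delta_j(z_0)\in[-1,1]$, and that this value is taken with multiplicity $r$. Then $\Delta_j^{-1}([-1,1])$ has $2r$ arcs at $z_0$, or $r$ arcs if the value is $\pm1$. By (S) all of them are real. So either $\Delta_j'(z_0)\ne0$, or $z_0$ is a \emph{double point}: a nondegenerate critical point with value $\pm1$ and with $|\Delta_j|<1$ on both sides.

On $R_j$ put $\nu_j=-\epsilon_j\im\kappa_j=-\epsilon_j\im\theta_j$, so that $\nu_j(0)=0$. Where $|\Delta_j|>1$, it is locally constant with values in $\pi\mathbb Z$. On the \emph{bands} $|\Delta_j|<1$ it increases strictly with $|z|$, by the Cauchy--Riemann equations and the inequality $\re\kappa_j>0$ above the axis.

\begin{lem}\label{S}
Property \textup{(S)} holds for every real $q\in L^2$.
\end{lem}

\begin{proof}
\emph{Limits.} Let $D$ be a large closed disc whose boundary comes from the interior of an annulus in $\ZZ$. Near the boundary, (S) holds by Lemma \ref{asy}(c), uniformly on compact sets of potentials. Suppose $q$ is a limit of potentials that satisfy (S) in $D$. Then $\varpi_j(\ell)$ is harmonic in the interior of $D$ off $R_j$. There
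\[
\ell_j=2\varpi_j(\ell)-\sum_{l\ne j}|\alpha_j(\alpha_l^\vee)|\,\varpi_l(\ell)
\]
is superharmonic, nonnegative and not identically zero. Hence it is positive, and $q$ satisfies (S) in $D$. In particular we may assume that the mean of $q$ is regular.

\emph{Constants.} Choose a regular $c_*$ as in \eqref{const}, in the same chamber as the mean of $q$. In \eqref{const} we may take $0\le\arg\xi_1\le\pi/h$. Then $\ell=\re((\xi_1+\bar\xi_2)\Lambda)$ and $\arg(\xi_1+\bar\xi_2)=\arg\xi_1$. So $\ell_j=0$ forces $\epsilon_j\xi_1^h>0$, whence $\epsilon_j(\xi_1^h+\xi_2^h)\ge2|\xi_0|^h$ and $z\in R_j$. Thus $c_*$ satisfies (S).

For this potential $M=e^U$, and $U$ has eigenvalues $\text{const}\pm\kappa_j$ on the real dominant plane. On the interval where $\nu_j>0$ we therefore have $\mathsf m=\cos\nu_j+J\sin\nu_j$, with $J$ real and continuous and $J^2=-1$. So in a continuous real frame,
\begin{equation}\label{sign}
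\mathsf m_{21}\sin\nu_j\ \text{ has the same sign on all bands in } R_j .
\end{equation}

\emph{Deformation.} Put $q_s=(1-s)c_*+sq$, and fix $D$ for this whole path. Suppose (S) holds in $D$ for $0\le s\le s_0$. The means are regular, so $\ell_j(0)>0$ for all $j$. The dominant planes thus form a real bundle over the rectangle $(R_j\cap D)\times[0,s_0]$, and we trivialize it.

At the outer end of $R_j\cap D$ we have $\nu_j\notin\pi\mathbb Z$ for all these $s$, by Lemma \ref{asy}(c). So each nonempty set $\{(n-1)\pi<\nu_j<n\pi\}$ is relatively open and meets every line $s=\text{const}$ in a nonempty interval. It is therefore connected. On it $\mathsf m$ has nonreal eigenvalues, so $\mathsf m_{21}\ne0$. Hence \eqref{sign} holds in $D$ at $s_0$.

For $s$ near $s_0$, the zeros of $\ell_j$ in $D$ lie near zeros $z_0$ belonging to $s_0$. We may assume that $z_0$ is interior. If $\Delta_j'(z_0)\ne0$, then $\Delta_j$ remains injective near $z_0$, and it takes real values only on the real axis.

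Now let $z_0$ be a double point, say with value $1$. By \eqref{sign}, $\mathsf m_{21}$ has opposite signs on its two sides. For $s$ near $s_0$, it thus vanishes at a nearby real point. There $\mathsf m$ is real and triangular, so $\Delta_j\ge1$. By the Morse lemma, $\Delta_j=\Delta_*(s)-w^2$ in a holomorphic coordinate $w$ that is real exactly on the real axis, and we have just shown that $\Delta_*(s)\ge1$. So $\Delta_j\in[-1,1]$ forces $w$ to be real.

Thus (S) persists in $D$ beyond $s_0$. Together with the first step this gives (S) in $D$ at $s=1$, and $D$ is arbitrarily large.
\end{proof}

In Lemma \ref{asy}(c) we now have $e^{\theta^\sharp}=e^\theta$. Deforming $q$ to $0$, where $\theta=\lambda\Lambda$, shows that $\theta^\sharp=\theta$. Hence $\nu_j\to\infty$ along $R_j$. For $a=(j,n)$ the \emph{gap} $G_a=\{\nu_j=\pi n\}$ is a compact interval or a point. For large $n$ the image of $\gamma_a$ surrounds $G_a$ and crosses the two adjacent bands.

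\section*{The Actions}

Let $\Gamma_a$ be a thin counterclockwise contour around $G_a$ that crosses the adjacent bands. Continue $\kappa_j$ through both bands by $\kappa_j(\bar z)=-\overline{\kappa_j(z)}$. Then $(\alpha_j^\vee,\theta)$, a constant multiple of $\kappa_j$, is single valued on $\Gamma_a$. Define
\begin{equation}\label{act}
I_a=\frac1{2\pi}\int_{G_a}(\alpha_j^\vee,\ell)\,\frac{dz}{|z|}=-\frac{\epsilon_j}{4\pi}\oint_{\Gamma_a}(\alpha_j^\vee,\theta)\,\frac{dz}z\ \ge0 .
\end{equation}
The same contour serves for nearby potentials, so $I_a$ is real analytic on $L^2$. Weak convergence of potentials implies locally uniform convergence of $M$, so $I_a$ is also weakly sequentially continuous. It is a spectral invariant, and in particular it is translation invariant.

Near each $M(z)$ with $z\in\Gamma_a$, the dominant plane defines $(\alpha_j^\vee,\theta)$ as a holomorphic class function $\varphi$ on the group. Define $\nabla\varphi$ by $(\nabla\varphi(M),\xi)=\frac d{dt}\varphi(e^{t\xi}M)|_{t=0}$. This gradient is equivariant and commutes with $M$. At regular semisimple elements it is conjugate to $\alpha_j^\vee$, so $\exp(2\pi\ii\nabla\varphi)=1$ everywhere. Put $X(x,z)=\nabla\varphi(\Psi M\Psi^{-1})$. Then $X$ is periodic, $X'=[U,X]$, and
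\[
\nabla I_a=K_\h,\qquad K=-\frac{\epsilon_j}{4\pi}\oint_{\Gamma_a}X\,\frac{dz}z .
\]
In particular $V_a=\partial\nabla I_a$ is an analytic vector field on $L^2_c$.

\begin{lem}\label{est}
Every real potential has a complex neighbourhood in $L^2$ on which all $I_a$ are holomorphic and
\[
\sum_a\Big(n\,|\langle\nabla I_a,f\rangle|+|\langle V_a,f\rangle|\Big)\le C\|f\| .
\]
At $q=0$ the Hessian of $I_a$ has rank at most two and involves only the Fourier modes $\pm n$.
\end{lem}

\begin{proof}
For the estimate it suffices to treat large $n$. Use Lemma \ref{asy} on $\gamma_a$, with $\xi=\alpha_j^\vee$. Since $[\tilde q,\tilde f]=0$, we have $\langle Y',\tilde f\rangle=\lambda\langle Y,[\tilde f,\Lambda]\rangle$. So both terms are constant multiples of $\oint\psi\,\langle Y,\phi\rangle\,d\lambda$, where $(\psi,\phi)$ is $(n/\lambda,\tilde f)$ or $(1,[\tilde f,\Lambda])$. In both cases $\phi$ is $\m$-valued, and
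\begin{equation}\label{split}
\langle Y,\phi\rangle=\langle\RR[\tilde q,\xi],\phi\rangle-\langle[\tilde q,Y],\RR\phi\rangle .
\end{equation}

In root and Fourier components, the first term is
\[
-\sum_{\beta,k}\frac{\beta(\xi)\,\hat q_\beta(k)\,\hat\phi_{-\beta}(-k)}{2\pi\ii k-\lambda\beta(\Lambda)} .
\]
A pole requires $\re(\lambda\beta(\Lambda))=0$. Inside $\gamma_a$ this forces $\beta=\pm\alpha_l$ with $\epsilon_l=\epsilon_j$, and then $\beta(\xi)\ne0$ forces $l=j$. So only two terms, with $k=\pm n$, survive the integration. Their sum over $a$ is at most $C\|q\|\|f\|$.

The second term is at most $C\|q\|\,\|Y\|_{L^4}\|\RR\phi\|_{L^4}$. The Hausdorff--Young and H\"older inequalities give
\[
\|\RR\phi\|_{L^4}^2\le C\sum_{\beta,k}|\hat\phi_\beta(k)|^2\,|2\pi\ii k-\lambda\beta(\Lambda)|^{-4/3}.
\]
For each $j$ the centres $\lambda_a$ form an arithmetic progression, and $\gamma_a\subset\ZZ$. Hence
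\[
\sum_a\sup_{\gamma_a}\|\RR\phi\|_{L^4}^2\le C\|\phi\|^2 .
\]
By Lemma \ref{asy}(a), the numbers $\sup_{\gamma_a}\|Y\|_{L^4}$ are square summable as well. The Cauchy--Schwarz inequality completes the estimate.

Near $q=0$ the construction of Lemma \ref{asy} applies with $p=\tilde q$ for every $n$, on a sufficiently small circle about $\lambda_a$. The Hessian comes from the first term of \eqref{split}, which proves the last assertion.
\end{proof}

\begin{lem}\label{trace}
For $q\in L^2_c$,
\begin{equation}\label{tr}
\|q-c\|^2=4\pi\sum_an\,I_a .
\end{equation}
The map $q\mapsto(nI_a)$ from $L^2_c$ to the space of summable sequences is continuous and proper.
\end{lem}

\begin{proof}
Continuity follows from Lemma \ref{est}, so we may prove \eqref{tr} for smooth $q$. Apply Cauchy's theorem to $((\theta,\theta)-(c,c))/z$ on large upper half-discs, and use Lemma \ref{asy}(b). Imaginary parts give
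\[
\int_{\mathbb R}\im(\theta,\theta)\,\frac{dz}z=-\pi\|q-c\|^2 .
\]
Now $\im(\theta,\theta)=2\sum_j(\alpha_j^\vee,\ell)\im\theta_j$. The $j$th term vanishes outside the gaps of node $j$, and $\im\theta_j=-\epsilon_j\pi n$ on $G_{(j,n)}$. This gives \eqref{tr}.

Suppose the images of a sequence of potentials converge. By \eqref{tr} a subsequence converges weakly. By weak continuity its limit has the limiting actions. By \eqref{tr} the norms converge, so the convergence is strong.
\end{proof}

\begin{lem}\label{per}
The flows of the $V_a$ are complete, isospectral and symplectic. They commute with each other and have period $4\pi$.
\end{lem}

\begin{proof}
Let $\mathfrak n_\pm,\mathfrak b_\pm$ be the standard nilpotent and Borel subalgebras, and let $K_-$ be the $\mathfrak n_-$ part of $K$. For $\mu\notin\Gamma_a$ put
\[
A(\mu)=-\frac{\epsilon_j}{4\pi}\oint_{\Gamma_a}\frac{X\,dz}{z-\mu}-K_- .
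\]
Since $X'=[U,X]$ and $[e_0,K_-]=0$,
\[
A'-[U(\mu),A]=-\frac{\epsilon_j}{4\pi}\Big[e_0,\oint X\,dz\Big]-K_-'+[U(0),K_-].
\]
The right side is independent of $\mu$ and lies in $\mathfrak b_-$. At $\mu=0$ we have $A\in\mathfrak b_+$, so the left side lies in $\mathfrak b_+$ and has Cartan part $K_\h'$. Both sides therefore equal $V_a$.

So along the flow of $V_a$ we have $\Psi(x,t)=g(x,t)\Psi(x,0)g(0,t)^{-1}$, where $g_t=Ag$ and $g|_{t=0}=1$. The flow is thus isospectral, and it is complete by Lemma \ref{trace}. We have $\omega(V_a,\cdot)=dI_a$ and $dI_b(V_a)=0$. Hence the flows are symplectic and commute.

The boundary values of $A$ on $\Gamma_a$ satisfy $A_{\rm in}-A_{\rm out}=-\frac{\ii}2\epsilon_jX$. By equivariance, $X(t)=\mathrm{Ad}_{g_{\rm out}}X(0)$. It follows that
\[
g_{\rm in}=g_{\rm out}\exp\big(-\tfrac\ii2\epsilon_jtX(0)\big).
\]
At $t=4\pi$ there is no jump, so $g$ is holomorphic on the Riemann sphere and is independent of $\mu$. Since $A(0)\in\mathfrak b_+$ and $A(\infty)\in\mathfrak n_-$, it is both upper triangular and lower unipotent. Hence $g=1$, and $q$ returns to its initial value.
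\end{proof}

\section*{The Linearization}

\begin{proof}[Proof of Proposition \ref{p1}]
\emph{The torus.} By Lemma \ref{est} and the Orlicz--Pettis theorem, $V_\tau=\sum\tau_aV_a$ converges in $L^2$ for every bounded real sequence $\tau$, uniformly for $\sup|\tau_a|\le4\pi$. These fields are holomorphic and uniformly bounded on a complex neighbourhood of each real point. They conserve the actions, whose level sets are compact. So their time-one maps $S_\tau$ are defined on all of $L^2_c$.

Cover a level set by finitely many such neighbourhoods. Gronwall's inequality shows that the $S_\tau$ are holomorphic and uniformly bounded on a complex ball about each real point. It also shows that they depend continuously on $\tau$ in the product topology. By Cauchy's formula their derivatives are strongly continuous in $\tau$.

Passing to the limit from finitely supported $\tau$, we obtain a continuous action of the compact group $\mathbb T^\infty=\prod_a\mathbb R/4\pi\mathbb Z$. It is isospectral and symplectic, and it commutes with translations. By \eqref{tr} it preserves $\|q-c\|$, so it fixes $c$.

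\emph{A Liouville field.} Average half the Euler field over the torus, using Haar measure:
\[
E(q)=\frac12\int_{\mathbb T^\infty}dS_\tau(q)^{-1}(S_\tau q-c)\,d\tau .
\]
This field is analytic and is invariant under the torus and under translations. It satisfies
\[
\mathcal L_E\omega=\omega,\qquad E(q)=\tfrac12(q-c)+O(\|q-c\|^2).
\]
Since $[E,V_a]=0$, we get $d(EI_a)=\mathcal L_E(\omega(V_a,\cdot))=dI_a$. Both $EI_a$ and $I_a$ vanish at $c$, so $EI_a=I_a$.

The flow $\varphi_t$ of $E$ therefore multiplies all actions by $e^t$. By Lemma \ref{trace} it is complete, and $\|\varphi_tq-c\|=e^{t/2}\|q-c\|$. Define
\[
\Phi(q)=\lim_{t\to+\infty}e^{t/2}(\varphi_{-t}q-c).
\]
On a small complex ball about $c$, the $t$-derivative of this expression is $O(e^{-t/2}\|q-c\|^2)$. So the limit is holomorphic there, with $d\Phi(c)=1$, and it is a local diffeomorphism. Every real orbit enters this ball, and $\Phi=e^{t/2}\,\Phi\circ\varphi_{-t}$. Hence $\Phi$ is a real analytic diffeomorphism of $L^2_c$ onto $L^2_0$.

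From the limit formula, $\Phi$ is symplectic, commutes with translations, and satisfies
\[
\|\Phi(q)\|=\|q-c\|,\qquad \Phi\circ S_\tau=dS_\tau(c)\,\Phi,\qquad I_a=I_a^{(2)}\circ\Phi .
\]
Here $I_a^{(2)}$ is the quadratic part of $I_a$ at $c$.

\emph{The linear model.} Let $\mathcal E_n\cong\h_{\mathbb C}$ be the space of real functions with Fourier modes $\pm n$. The operators $L_a=dV_a(c)$ commute with translations, and their flows preserve the norm. So they act on each $\mathcal E_n$ by skew-Hermitian matrices. By Lemma \ref{per} their eigenvalues lie in $\frac\ii2\mathbb Z$. They depend continuously on $c$, so their ranks do not depend on $c$.

By Lemma \ref{est}, $L_{(j,n)}$ therefore has complex rank at most one on $\mathcal E_n$ and vanishes on the other modes. Transporting \eqref{tr} by $\Phi$ gives $\sum_a2\pi n\,I_a^{(2)}(f)=\frac12\|f\|^2$. Hence $\sum_jL_{(j,n)}=\ii$ on $\mathcal E_n$. As $\dim_{\mathbb C}\mathcal E_n=N$, the operators $-\ii L_{(j,n)}$ are the projections onto the vectors $b_{(j,n)}$ of an orthonormal basis. Define $\zeta$ by
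\[
\Phi(q)=\sum_a\sqrt{2\pi n}\,\big(\zeta_ab_ae^{2\pi\ii nx}+\text{complex conjugate}\big).
\]
Then $I_a=|\zeta_a|^2$, and $S_\tau$ multiplies $\zeta_a$ by $e^{\ii\tau_a}$. This proves (ii) and (iii). Potentials with equal actions lie on one orbit of the torus, which proves (iv).

\emph{Regularity.} A function $q$ lies in $H^k$ exactly when $s\mapsto q(\cdot+s)$ is $C^k$ with values in $L^2$. The maps $\Phi^{\pm1}$ are analytic and commute with translations, so they preserve $H^k$. By the chain rule, $\partial^k\Phi(q)$ is a finite sum of terms $d^r\Phi(q)[q^{(k_1)},\dots,q^{(k_r)}]$. These are analytic from $H^k$ to $L^2$, and the same holds for $\Phi^{-1}$. This proves (i).
\end{proof}

\section*{The Flows}

\begin{proof}[Proof of Proposition \ref{p2}]
The field $\partial\nabla\HH$ maps $H^m$ continuously to $L^2$. Since $X'=[U,X]$, integration by parts gives $\langle X,A'-[U,A]\rangle=0$. By \eqref{ds} we get $\langle\nabla I_a,\partial\nabla\HH\rangle=0$, that is, $d\HH(V_a)=0$.

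So $\HH$ is an analytic function on $\mathfrak s^m$ that is invariant under rotation of each coordinate. Hence $\partial\HH/\partial\bar\zeta_a=\Omega_a\zeta_a$, where $\Omega_a=\partial\HH/\partial I_a$ is real, continuous and constant on tori. Every solution in the stated class obeys \eqref{lin}, which gives uniqueness.

Conversely, $(\ii\Omega_a\zeta_a)$ is the image of $\partial\nabla\HH$ under the differential of the coordinate map, so it lies in $\mathfrak s^0$. Thus $\zeta_a(t)=e^{\ii\Omega_at}\zeta_a(0)$ is continuous in $\mathfrak s^k$, is $C^1$ in $\mathfrak s^0$, and solves the equation. It is a linear motion on a compact torus in $\mathfrak s^k$, so its image in $H^k_c$ is almost periodic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
\emph{A second trace formula.} For $G_2$ write $\theta=\xi_1\Lambda+\xi_2\bar\Lambda$ and $P(\theta)=\xi_1^6+\xi_2^6$. Let $q$ be smooth. Truncate the formal diagonalization of \cite{DS} at a high order, and apply the first step of Lemma \ref{asy} to the remainder. The exponents of $G_2$ are $1$ and $5$, so by Lemma \ref{g2}
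\[
\xi_1=\lambda+C_0\HH\lambda^{-5}+O(\lambda^{-6}),\qquad\xi_2=O(\lambda^{-1}),\qquad P(\theta)=z+6C_0\HH+O(\lambda^{-1})
\]
on $\ZZ$, with a constant $C_0\ne0$.

For a node $j$, let $\sigma=\alpha_j(\theta)/|\alpha_j|$, and let $w$ be the orthogonal unit coordinate. It is a real multiple of $\theta_l$, where $l$ is the other node. Then $(\theta,\theta)=\sigma^2+w^2$, and $P$ is a nonzero real multiple of
\[
\sigma^6-15\sigma^4w^2+15\sigma^2w^4-w^6 .
\]
On $R_j$ outside the gaps, $w$ and $\sigma^2$ are real. So $P(\theta)$ extends by reflection to a function holomorphic off the gaps. In particular $C_0$ is real. Cauchy's formula on large circles gives
\begin{equation}\label{tr2}
\HH=\frac{P(c)}{6C_0}+\sum_a\HH_a,\qquad\HH_a=\frac1{12\pi\ii C_0}\oint_{\Gamma_a}P(\theta)\,\frac{dz}z .
\end{equation}
Each $\HH_a$ is analytic on $L^2_c$, is constant on tori, and vanishes when $I_a=0$.

\emph{The high gaps.} Work on a small complex $H^1$ neighbourhood of a real point. By Proposition \ref{p1}(i), $\sum n^3|I_a|$ is bounded there. Put $\sigma=\sigma_n+y$ with $\sigma_n=-2\pi\ii\epsilon_jn/|\alpha_j|$, and put $W=w^2+\sigma_n^2$.

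For real $q$, the function $y$ changes sign across $G_a$. So $y^2$ and $W$ extend holomorphically inside $\gamma_a$. This property is expressed by the vanishing of contour moments, which are holomorphic in $q$. Hence it persists for complex $q$.

On $\gamma_a$ we have $y=C_j(\lambda-\lambda_a)+O(n^{-1})$ with $C_j\neq0$. By Rouch\'e's theorem,
\[
y=\psi(\lambda)\sqrt{(\lambda-\lambda_*)^2-r^2},
\]
where $r$ and $\lambda_*-\lambda_a$ are $o(1)$, and $\psi=C_j+o(1)$ is holomorphic in the disc. Shrink the contour to the segment $[\lambda_*-r,\lambda_*+r]$. Then \eqref{act} gives $|r|^2\asymp n|I_a|$.

On $\gamma_a$ we have $W=(\theta,\theta)-2\sigma_ny-y^2$, and $y=\psi\cdot(\lambda-\lambda_*)+O(r^2)$. Cauchy's formula and Lemma \ref{asy}(b) therefore give, on the segment,
\[
W=\langle q,q\rangle+O(n^{-1}+n|r|),\qquad y=O(r).
\]

Only the part of $P$ that is odd in $y$ contributes to $\HH_a$. Up to a constant factor it is $yQ$, where
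\[
Q=96\sigma_n^5-120\sigma_n^3W+30\sigma_nW^2+(80\sigma_n^3-60\sigma_nW)y^2+6\sigma_ny^4 .
\]
Thus $\HH_a$ is a constant times $I_a$ times the mean of $Q$ over the segment $\lambda=\lambda_*+tr$, with weight $\sqrt{1-t^2}\,\psi/\lambda$. This weight has nearly constant argument. We conclude that
\begin{equation}\label{Ha}
\HH_a=I_a\Big(A_jn^5+B_jn^3\langle q,q\rangle+O\big(n^2+n^3(n^3|I_a|)^{1/2}\big)\Big),
\end{equation}
with nonzero real constants $A_j,B_j$. The same proof gives \eqref{Ha} uniformly on real sets that are bounded in $H^1$.

\emph{Part} (i). By \eqref{Ha}, the series $\HH'=\sum_a(\HH_a-A_jn^5I_a)$ converges boundedly on the complex neighbourhood. So $\HH'$ is analytic on $H^1_c$, and it is constant on tori. By \eqref{tr2},
\[
\Omega_a=A_jn^5+\partial\HH'/\partial I_a ,
\]
and the right side is continuous on $\mathfrak s^1$. Hence $\zeta\mapsto(e^{\ii\Omega_at}\zeta_a)$ is continuous from $\mathfrak s^k$ to $C([-T,T];\mathfrak s^k)$. Indeed, finitely many coordinates depend continuously on the data, and the norm of the tail does not change in time. Proposition \ref{p1}(i) gives (i).

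\emph{Part} (ii). Fix $j$ and $0<\varepsilon\le1$, and put $b=(j,1)$, $a=(j,n)$. For $1\le J\le2$ consider the smooth potential with
\[
\zeta_b=\sqrt J,\qquad\zeta_a=\sqrt{\varepsilon n^{-3}},
\]
and all other coordinates zero. These potentials form a relatively compact set in $L^2$. They are bounded in $H^1$, because $q'=d\Phi^{-1}(\Phi q)\,(\Phi q)'$. Put $r_n(J)=\HH_a-A_jn^5I_a$. By \eqref{tr} and \eqref{Ha},
\[
r_n(2)-r_n(1)=4\pi B_j\varepsilon+O(\varepsilon^{3/2})+o(1)\qquad(n\to\infty).
\]
By the mean value theorem, this difference equals $r_n'(J_n)$ for some $J_n\in[1,2]$. Choose $\varepsilon$ small and pass to a subsequence, so that $J_n\to J_*$ and $r_n'(J_n)\to\Omega_*$ with $0<|t\,\Omega_*|<2\pi$.

The data with $J=J_n$ converge in $L^2$ to the smooth potential whose only nonzero coordinate is $\zeta_b=\sqrt{J_*}$. By interpolation they converge in every $H^s$ with $s<1$. By \eqref{tr2}, their frequencies are
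\[
\Omega_b=\partial\HH_b/\partial I_b+r_n'(J_n).
\]
The first term is continuous on $L^2_c$, and it tends to the frequency of the limiting potential. So at time $t$ the solutions converge in $L^2$ to the solution of the limiting datum with its coordinate $\zeta_b$ multiplied by $e^{\ii t\Omega_*}\ne1$. This proves (ii).
\end{proof}

The results pass to reductions. By uniqueness, a flow \eqref{ds} that commutes with a symmetry of the extended Dynkin diagram preserves the fields fixed by that symmetry. The Kupershmidt equation arises in this way from $A_2$ \cite{DS}, so Proposition \ref{p2} applies to it. Its solutions solve \eqref{sys} with $v=0$, and Proposition \ref{p3}(i) then shows that it is globally well posed in $H^1_c$ as well.

\end{document}
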